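\documentclass{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{exa}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ideal}[1]{\langle#1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Free complete intersections]{Free complete intersections with Saito's normal crossing condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Saito's normal crossing condition controls a singularity in codimension one.
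We study what it implies, together with freeness, for the whole of a complete intersection singularity of arbitrary dimension and codimension.
There are exactly six such surface germs, two of which are not semi-log canonical.
If neither of these two occurs as a transversal singularity, then the germ is semi-log canonical and, up to a smooth factor, is defined by explicit equations attached to an oriented forest.
Every forest occurs.
This gives normal forms for all free semi-log canonical complete intersections, finitely many in each dimension, and a characterization of products of normal crossing divisors.
\end{abstract}

\maketitle

\section*{Introduction}

Saito~\cite{Sai80} asked when the residues of all logarithmic $1$-forms along a reduced hypersurface are weakly holomorphic.
Granger and Schulze~\cite{GS14} proved that this happens exactly when the hypersurface is normal crossing in codimension one.
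Freeness is expected to propagate such information to all codimensions.
Faber~\cite{Fab15} conjectured that a free divisor with radical Jacobian ideal is a normal crossing divisor, and \cite[Thm.~1.8]{GS14} proves this when the normalization is smooth.

Schulze~\cite{Sch16} carried both notions beyond hypersurfaces.
A reduced equidimensional complex analytic germ $X$ satisfies \emph{Saito's normal crossing condition (SNCC)} if its regular differential $0$-forms are weakly holomorphic.
A reduced complete intersection is \emph{free} if its Jacobian ideal is a maximal Cohen--Macaulay module.
His main theorem describes free singularities with SNCC in codimension one.
Pol~\cite{Pol20} and Epure and Pol~\cite{EP21} developed the theory of freeness further and gave examples, among them products of free singularities and certain subspace arrangements.

In this article we describe the singularities themselves.
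The obvious examples are the \emph{polystable} ones, that is, products of normal crossing divisors.
There are further examples of two different kinds.
The first kind consists of two surfaces,
\begin{align*}
M_3&\colon\ a_1a_2a_3=0,&w^2&=a_1^2+a_2^2+a_3^2+2(a_1a_2+a_2a_3-a_3a_1),\\
M_4&\colon\ a_1a_3=a_2a_4=0,&w^2&=a_1^2+\dots+a_4^2+2(a_1a_2+a_2a_3+a_3a_4-a_4a_1).
\end{align*}
They are unions of six and eight planes, whose dual graphs are $K_{3,3}$ and the Wagner graph.
In \S\ref{s2} we prove the following.

\begin{mthm}\label{surf}
Up to isomorphism there are exactly six free complete intersection surface germs satisfying SNCC: the smooth germ, $\{xy=0\}$, $\{xyz=0\}$, $\{x_1y_1=x_2y_2=0\}$, $M_3$ and $M_4$.
\end{mthm}

The second kind starts in dimension three.
By a \emph{forest} $\Phi$ we mean a finite set of vertices and a finite set of arrows with the following properties.
Each arrow leaves a vertex.
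It either enters another vertex or has a loose end, in which case it is a \emph{leg}.
The underlying undirected graph has no cycles, and at least two arrows leave each vertex.
Take a coordinate $x_e$ for each arrow $e$, and let $X_\Phi$ be the germ at $0$ defined by
\begin{equation}\label{qv}
q_v:=\sum_{e\text{ enters }v}x_e-\prod_{e\text{ leaves }v}x_e=0\qquad\text{for all vertices }v.
\end{equation}
If all arrows are legs then $X_\Phi$ is polystable.
The smallest other example is the threefold
\[
xz=yz'=0,\quad z+z'=uv,
\]
which has five smooth branches.
Our main result says that this construction is exhaustive once $M_3$ and $M_4$ are excluded.

\begin{mthm}\label{main}
For a reduced complete intersection germ $X$ the following are equivalent.
\begin{enumerate}[(a)]
\item $X$ is free, satisfies SNCC, and has no transversal singularity of type $M_3$ or $M_4$ in codimension two.
\item $X$ is free, and semi-log canonical in codimension two.
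\item $X$ is free and semi-log canonical.
\item $X\cong X_\Phi\times(\CC^k,0)$ for some forest $\Phi$ and some $k\ge0$.
\end{enumerate}
\end{mthm}

\begin{mcor}\label{cor}
In each dimension there are only finitely many isomorphism classes of germs as in Theorem~\ref{main}.
A reduced germ whose tangent cone is a complete intersection is polystable if and only if it is free and is semi-log canonical in codimension two.
\end{mcor}

For hypersurfaces Theorem~\ref{main} reduces to the statement conjectured by Faber.
That case is only our starting point.
It follows in \S\ref{s1} by combining the approach of \cite{GS14,Sch16} with a regularity criterion of Kunz and Waldi~\cite{KW88}.
In any codimension this turns the hypotheses into a linear independence condition on the tangent spaces of the branches.
The work lies in classifying the complete intersections that satisfy it.
In \S\ref{s3} we compute the conormal module of a branch.
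In \S\ref{s4} we use Grothendieck's purity and parafactoriality theorems to show that $X$ is defined by reducible equations.
In \S\ref{s5} we build the forest from their factors.

We do not classify the higher-dimensional germs that do have $M_3$ or $M_4$ as a transversal singularity (see Example~\ref{exotic}).

\section{Jacobian ideal and tangent spaces}\label{s1}

All spaces are complex analytic germs at $0$, or small representatives of them.
Let $X$ be a reduced complete intersection of dimension $r\ge1$ and embedding codimension $c$.
Unless stated otherwise it is minimally embedded, with ideal $I=\ideal{f_1,\dots,f_c}\subseteq\mm^2$.
We write $TY$ for the Zariski tangent space of $Y$ at $0$.
The irreducible components of $X$ are its \emph{branches}.

Let $\nu\colon\tilde X\to X$ be the normalization, $C_X$ the conductor and $J_X$ the Jacobian ideal.
In the canonical module $\omega_X\cong\O_X$ the K\"ahler $r$-forms generate $J_X\omega_X$, and $\nu_*\omega_{\tilde X}=C_X\omega_X$.
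If $X$ is free then SNCC is equivalent to $J_X=C_X$ (see \cite[\S5]{Sch16} for these facts).

The following criterion goes back to Kunz and Waldi (see \cite[\S5]{KW88}).
We include a proof in the analytic setting.

\begin{lem}\label{KW}
A normal Cohen--Macaulay germ $Y$ of dimension $r$ is smooth if $\omega_Y$ is generated by K\"ahler forms.
\end{lem}

\begin{proof}
Let $\pi\colon Y\to\CC^r$ be a general linear projection, so that $|y|=O(|\pi(y)|)$ on $Y$.
Then $\O_Y$ is free over $\O_{\CC^r}$, and the trace identifies $\omega_Y$ with $\Hom(\O_Y,\Omega^r_{\CC^r})$.
If $\deg\pi\ge2$ then some $s\in\mm_Y$ is part of a basis.
Hence $\Tr(s\eta)(0)\ne0$ for some K\"ahler form $\eta$.
Let $B_\epsilon\subset\CC^r$ be the ball of radius $\epsilon$.
The volume of $\pi^{-1}B_\epsilon$ is $O(\epsilon^{2r})$, so
\[
\int_{B_\epsilon}|\Tr(s\eta)|^2\le\deg\pi\int_{\pi^{-1}B_\epsilon}|s|^2|\eta|^2=O(\epsilon^{2r+2}).
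\]
This forces $\Tr(s\eta)(0)=0$, a contradiction.
\end{proof}

\begin{dfn}
We call $X$ \emph{independent} if its branches $P$ are smooth and the Pl\"ucker vectors of the spaces $TP$ are linearly independent in $\bigwedge^rTX$.
\end{dfn}

A \emph{slice} of $X$ along an irreducible analytic subset $S$ is the germ of $X\cap L$ at a general point of $S$, where $L$ is a submanifold transversal to $S$ of complementary dimension.
This is what we mean by a transversal singularity.

\begin{lem}\label{basic}
Let $X$ be independent with $e$ branches.
\begin{enumerate}[(a)]
\item We have $2^c\le\prod_j\ord f_j\le e\le\binom{r+c}c$.
The middle inequality is an equality if and only if the initial forms of the $f_j$ are a regular sequence.
In that case the tangent cone is the reduced union of the $TP$.
\item Spaces $TP$ lying in a common $(r+1)$-dimensional space are defined there by linearly independent linear forms.
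In particular, $X$ is a normal crossing divisor if $c\le1$.
\item Every slice of $X$, and every $r$-dimensional complete intersection contained in $X$, is reduced and independent.
\item If two branches meet in dimension $r-1$ then their union is a normal crossing divisor in a smooth germ.
Moreover, $X$ is a normal crossing divisor in codimension one.
\end{enumerate}
\end{lem}

\begin{proof}
The multiplicity of $X$ is $e$.
So (a) combines the usual multiplicity bound with $e\le\dim\bigwedge^rTX$.
Its last claim holds because a complete intersection of degree $e$ containing $e$ distinct linear components is their reduced union.
Part (b) follows from $\bigwedge^rW\cong W^*$ for $\dim W=r+1$.

The spaces in (c) are generically reduced complete intersections, hence reduced.
Independence persists at nearby points, passes to subsets of branches, and is unaffected by dividing out the common subspace $T_pS$.

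In (d) the two tangent spaces differ, so the scheme-theoretic intersection is a smooth hypersurface in each branch.
Extend coordinates on it to both branches.
The two parametrizations glue to an immersion of $\{xy=0\}\subset\CC^{r+1}$.
Finally, a one-dimensional slice has $2^c\le e\le c+1$, and so has at most two branches.
\end{proof}

\begin{prp}\label{crit}
The following are equivalent.
\begin{enumerate}[(a)]
\item $X$ is free and satisfies SNCC.
\item $X$ is free and is a normal crossing divisor in codimension one.
\item $X$ is free and $J_X$ is radical.
\item $X$ is independent.
\end{enumerate}
\end{prp}

\begin{proof}
If $X$ is free then $J_X\subseteq C_X$ are both reflexive, so their equality can be tested in codimension one.
It holds at normal crossings.
It also holds at a height one prime where $J_X$ localizes to the maximal ideal, since $X$ is not normal there.
Thus each of (a), (b), (c) implies that $J_X=C_X$ is maximal Cohen--Macaulay.

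Then $\O_{\tilde X}=\Hom(C_X,\O_X)$ is Cohen--Macaulay and $\Omega_X^r\to\nu_*\omega_{\tilde X}$ is onto.
By Lemma~\ref{KW}, $\tilde X$ is smooth.
Evaluating at the $e$ points of $\nu^{-1}(0)$ gives a surjection $\bigwedge^r(TX)^*\to\CC^e$.
So $\nu$ is an immersion and (d) holds.

Conversely, (d) and Nakayama's lemma show that $\Omega^r_X\to\bigoplus_P\omega_P$ is onto.
Hence $J_X=C_X\cong\bigoplus_P\O_P$, which gives (a), and Lemma~\ref{basic}(d) gives (b).
The ideal $J_X$ is then unmixed and generically radical, which gives (c).
\end{proof}

The freeness of generic subspace arrangements in \cite[Thm.~3.8]{EP21} is closely related to the implication from (d) to (a).

From now on $X$ is independent.
Two branches are \emph{adjacent} if they meet in dimension $r-1$, and their intersection is then an \emph{edge}.
This defines the \emph{dual graph} of $X$.
It is connected because $X$ is Cohen--Macaulay.
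For an edge $H\subset P$ we denote by $P_H$ the other branch through $H$ and by $x_H\in\O_P$ an equation of $H$.

The conormal module of a branch $P$ in $X$ has a minimal resolution by free $\O_P$-modules of rank $c$,
\begin{equation}\label{res}
0\to I\otimes\O_P\to I_P/I_P^2\to G_P\to0.
\end{equation}
Its support is the set of singular points of $X$ on $P$.
This set therefore has pure codimension one and is the union of the edges in $P$.
Restriction to $P_H$ maps $G_P$ onto the conormal module of $H$ in $P_H$.
Trivializing the latter gives a surjection $v_H\colon G_P\to\O_H$, which is an isomorphism at general points of $H$.
Hence the determinant of \eqref{res} is $\prod_Hx_H$ up to a unit.
As $G_P$ has projective dimension at most one, the $v_H$ define an inclusion
\begin{equation}\label{incl}
G_P\subseteq\bigoplus_{H\subset P}\O_H,
\end{equation}
and membership in $G_P$ can be tested in codimension two on $P$.

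\section{Surface singularities}\label{s2}

In this section $r=2$.
The projectivizations of $M_3$ and $M_4$ are graph curves in the sense of Bayer and Eisenbud~\cite{BE91}.
Independence of the Pl\"ucker vectors of such a curve is part of the surjectivity of its Gaussian map, whose connection with nonplanarity is known from \cite{CHM88,CF92}.
We only need a direct computation.

The planes of $M_k$ are given by $w=\pm(a_i+a_{i+1})$ for $i<k$ and $w=\pm(a_k-a_1)$, over the corresponding coordinate planes.
Their Pl\"ucker vectors are
\[
e_i\wedge e_{i+1}\pm(e_i-e_{i+1})\wedge e_w\quad(i<k),\qquad e_k\wedge e_1\mp(e_k+e_1)\wedge e_w.
\]
Since $e_1-e_2,\dots,e_{k-1}-e_k,e_k+e_1$ are linearly independent, $M_3$ and $M_4$ are independent.
So are the other four germs in Theorem~\ref{surf}.

\begin{lem}\label{strict}
An independent surface with $c\ge2$ has equations whose initial forms are a regular sequence of degrees $(2,2)$, $(2,3)$ or $(2,2,2)$.
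\end{lem}

\begin{proof}
By Lemma~\ref{basic}(a), either $c=2$ and $e\le6$, or $c=3$ and $e\le10$.
If some minimal generator of $I$ has order at least $3$, the same lemma gives the case $(2,3)$.
So assume that the quadratic parts of the $f_j$ are linearly independent but not a regular sequence.
Then $e>2^c$.

If $c=2$ the quadrics have the form $xy,xz$.
At most three planes $TP$ lie in $\{x=0\}$, and at most one does not.
This contradicts $e>4$.

If $c=3$, the base locus $B\subset\PP^4$ of the net of quadrics contains $e\ge9$ lines with independent Pl\"ucker vectors.
Up to scaling, at most one nonzero $2$-form annihilates all of them.
A member of rank $1$ or $3$ would give at least three independent such forms, and a member $xy$ gives $dx\wedge dy$.
A pencil of binary quadrics contains a square.
So the net has no member of rank $3$ and at most one reducible member.

This restricts $B$, which has dimension at least two.
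It contains no hyperplane.
It contains no quadric surface, and no two planes meeting in a line, since two independent members would be divisible by the equation of their span.
It contains no two planes meeting in a point, since the net would lie in $\ideal{x_0,x_1}\cdot\ideal{x_2,x_3}$ and have infinitely many reducible members.
An irreducible cubic surface in $B$ would be a nondegenerate scroll, whose net of quadrics has a member of rank $3$.
An irreducible quartic surface in $B$ would be the intersection of two members and would lie on only a pencil.
Thus the two-dimensional part of $B$ is a single plane $\Pi$.

Two general members intersect in a surface of degree $4$ that is connected in codimension one.
If it has components other than $\Pi$, a third member cuts them in a curve of degree at most $6$ with a component in $\Pi$.
So at most five of our lines lie outside $\Pi$, and at most three lie inside.
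This contradicts $e\ge9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surf}]
By Proposition~\ref{crit} and Lemma~\ref{basic}(b) we may assume that $X$ is independent with $c\ge2$.
By Lemma~\ref{strict} its tangent cone $X_0$ is an independent complete intersection, of degrees $d_j$ say.
For both $X$ and $X_0$ the determinant of \eqref{res} has order $\sum(d_j-1)$.
Both dual graphs are therefore regular of this valence.
The first is contained in the second, so they coincide.

Suppose that four branches form a $4$-cycle whose edges have linearly independent tangent lines.
Parametrize the four edges and extend the parametrizations to the branches.
They glue to an immersion of $\{x_1y_1=x_2y_2=0\}\subset\CC^4$, so the union of the four branches is isomorphic to this germ.
This settles the case $(2,2)$.

In the other two cases $\PP X_0$ is a nodal union of lines with three nodes on each line, and it is canonically embedded by adjunction.
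So $X_0$ is determined by its dual graph.
A triangle in the graph would span a plane contained in all quadrics of the ideal.
This is impossible for degrees $(2,2,2)$.
For degrees $(2,3)$ it would make the quadric reducible, although the six Pl\"ucker vectors span $\bigwedge^2\CC^4$.

The connected trivalent graphs without triangles on six or eight vertices are $K_{3,3}$, the cube and the Wagner graph.
The cube belongs to
\[
x_1y_1=x_2y_2=x_3y_3=\textstyle\sum_i(x_i+y_i)=0.
\]
This surface is not independent, because $\bigwedge_i(dx_i+dy_i)$ vanishes on its linear span.
So there is at most one possible $X_0$ in each case, and $X_0\cong M_k$ with $k=3$ or $4$.

The planes of $M_k$ in $\{a_i=0\}$ form an adjacent pair if $k=3$, and a $4$-cycle as above if $k=4$.
The corresponding branches of $X$ thus lie in a smooth hypersurface tangent to $\{a_i=0\}$.
Take its equation as the new $a_i$.
Then the monomial equations of $M_k$ hold on $X$.
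By Weierstrass preparation the last equation becomes $w^2=g(a)$.

After reparametrizing the axes, $g=a_i^2$ on the $a_i$-axis.
On the $(a_i,a_{i+1})$-plane, with indices modulo $k$, the function $g$ is a square, so there
\[
g=(a_i\pm a_{i+1}+a_ia_{i+1}u_i(a_i,a_{i+1}))^2.
\]
The coordinates $a_i(1+a_{i+1}u_i)$ and $w$ now identify $X$ with $M_k$.
\end{proof}

\begin{exa}\label{exotic}
Write the equations of $M_3$ as $a_1a_2a_3=Q=0$.
The threefold $a_1a_2a_3=tQ=0$ in $\CC^5$ consists of $M_3\times\CC$ and three branches in $\{t=0\}$.
It is independent and has transversal type $M_3$ along the $t$-axis.
It has nine branches, so $M_3$ does not split off as a factor.
\end{exa}

\section{Conormal modules}\label{s3}

We call $X$ \emph{mild} if it is independent and no subset of codimension two lies on more than four branches.
By Proposition~\ref{crit} and Theorem~\ref{surf}, this is condition (a) of Theorem~\ref{main}.
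Mildness passes to slices and to $r$-dimensional complete intersections contained in $X$.
In this section and the next, $X$ is mild and singular, and $r\ge3$.

A \emph{flat} is an irreducible subset $F\subset X$ of codimension two lying on at least three branches.
The slice along $F$ is $\{xyz=0\}$ or $\{x_1y_1=x_2y_2=0\}$.
Accordingly the branches through $F$ form a triangle or an induced $4$-cycle in the dual graph, which we call the \emph{triangle} or \emph{square} of $F$.
By semicontinuity along $F$,
\begin{equation}\label{span}
\dim(TP_1+\dots+TP_4)\le r+2\quad\text{for every square }P_1,\dots,P_4.
\end{equation}

Fix a branch $P$.
Let $\Gamma_P$ be the graph whose vertices are the edges $H\subset P$, with $H\sim H'$ if $P_H$ and $P_{H'}$ are adjacent.
For $H\ne H'$ all components of $H\cap H'$ are flats.
They are triangle flats if $H\sim H'$ and square flats otherwise.
We call the connected components of $\Gamma_P$ \emph{blocks}.
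For a subset $\beta$ of a block set
\[
S(\beta):=\Bigl\{(a_H)\in\bigoplus_{H\in\beta}\O_H\Bigm|a_H=a_{H'}\text{ on }H\cap H'\text{ if }H\sim H'\Bigr\}.
\]

\begin{lem}\label{blocks}
For suitable trivializations in \eqref{incl}, $G_P=\bigoplus_\beta S(\beta)$, where $\beta$ runs over the blocks.
The space $W_\beta:=TP+TP_H$ is the same for all $H\in\beta$, and it contains no $TP_H$ with $H\notin\beta$.
The edges in a block form a normal crossing divisor in $P$.
\end{lem}

\begin{proof}
At a general point of a square flat in $H\cap H'$ we have $G_P=\O_H\oplus\O_{H'}$.
At a general point of a triangle flat, $X$ is a normal crossing divisor and $G_P\cong\O_P/\ideal{x_Hx_{H'}}$.
So if $H\sim H'$ then $v_H$ and $v_{H'}$ are proportional along $H\cap H'$, in particular at $0$.
As a linear form on $G_P/\mm G_P=(TX/TP)^*$, the value $v_H(0)$ spans $(TP+TP_H)/TP$.
Hence $W_\beta$ is well defined, and Lemma~\ref{basic}(b) gives the last claim.

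Choose $g\in G_P$ with all $v_H(g)(0)\ne0$ and normalize so that $v_H(g)=1$.
The test in codimension two now gives $G_P=\bigoplus S(\beta)$.
It follows that the forms $v_H(0)$ of different blocks are linearly independent.
\end{proof}

\begin{lem}\label{P4}
Let $H\not\sim H'$ be distinct edges in a block $\beta$, and let $Q$ be the branch opposite to $P$ in the square of $F=H\cap H'$.
Then the image of $(v_H,v_{H'})\colon G_P\to\O_F^2$ is identified, as a quotient of $G_P$, with the conormal module of $F$ in $Q$.
Moreover, $\Gamma_P$ has no induced path or cycle on four vertices.
\end{lem}

\begin{proof}
The Pl\"ucker vectors of $TP$, $TP_H$, $TP_{H'}$ span those of all hyperplanes in $W_\beta$ containing $TF$.
By independence, $TQ\not\subset W_\beta$.
As $Q$ is adjacent to $P_H$ and $P_{H'}$, it follows that $TQ\cap W_\beta=TP_H\cap TP_{H'}$, and so $TQ\cap TP=TF$.
Thus $G_P$ surjects onto the conormal module of $F$ in $Q$, which is free of rank two.
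Both quotients in the claim are torsion-free quotients of rank two of $G_P\otimes\O_F$, which itself has rank two.
So they agree.

The image in $\O_F^2$ is $\{(a,a')\mid a-a'\in\mathfrak a\}$ for an ideal $\mathfrak a$, which must therefore be principal.
Use the equations of the edges in $\beta$ as coordinates and compare coefficients of monomials.
This shows that $\mathfrak a$ is generated by the products $\prod_{E\in\Sigma}x_E$, where $\Sigma\subseteq\beta\setminus\{H,H'\}$ separates $H$ from $H'$ in $\beta$.
Hence an intersection of separating sets is separating.
For an induced path $H,H_1,H_2,H'$ this fails for the two sets $\beta\setminus\{H,H',H_i\}$.

Suppose that $H_1,\dots,H_4$ is an induced cycle.
Localized at the prime of $H_1\cap\dots\cap H_4$, the same comparison of coefficients gives an exact sequence
\[
0\to S(\beta)\to\bigoplus_i\O_{H_i}\to\bigoplus_i\O_{H_i\cap H_{i+1}}\to\O_{H_1\cap\dots\cap H_4}\to0.
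\]
The last three terms have depth $3$, $2$, $0$.
So the first has depth $2$ and projective dimension $2$, contrary to \eqref{res}.
\end{proof}

A connected graph without induced paths or cycles on four vertices has a vertex adjacent to all others (Wolk~\cite{Wol65}).
Call the set of all such vertices of a block its top \emph{layer}.
Removing it leaves either nothing or at least two components.
Their top layers are its \emph{children}.
Iterating, we partition each block into layers forming a rooted tree.
Two vertices are adjacent exactly when their layers are comparable.
The maximal cliques of $\Gamma_P$ therefore correspond to the bottom layers.

For a layer $\gamma$ set $m_\gamma:=\prod_{H\in\gamma}x_H$.
If $\gamma$ is the top layer of $\beta$ and the $\beta_i$ are the components of $\beta\setminus\gamma$, there is an exact sequence
\[
0\to\bigoplus_iS(\beta_i)\xrightarrow{\,m_\gamma\,}S(\beta)\to\O_P/\ideal{m_\gamma}\to0.
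\]
Let $g_\gamma\in G_P$ be equal to $\prod_{\delta\text{ above }\gamma}m_\delta$ on the edges in or below $\gamma$, and zero on the others.
By induction, $G_P$ is presented by the generators $g_\gamma$ and the relations
\begin{equation}\label{pres}
m_\gamma g_\gamma=\sum_{\delta\text{ child of }\gamma}g_\delta.
\end{equation}

Call an edge \emph{simple} if it lies in only one maximal clique of the dual graph.
An edge $H\subset P$ is simple exactly when its layer is a bottom layer.
Let $N_H\subseteq I\otimes\O_H$ consist of the elements whose differential vanishes along $H$.
It does not depend on which branch through $H$ is used.

\begin{lem}\label{colour}\
\begin{enumerate}[(a)]
\item If $H$ is not simple then $N_H\subseteq\mm(I\otimes\O_H)$.
If $H$ is simple then $N_H$ is a subbundle of rank one.
We call its fibre in $I/\mm I$ the \emph{colour} of $H$.
\item The branch $P$ lies in exactly $c$ maximal cliques.
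The simple edges in $P$ of each such clique have a common colour, and these $c$ colours span $I/\mm I$.
\item The tangent spaces of the branches span $TX$.
\end{enumerate}
\end{lem}

\begin{proof}
For each layer with children, use \eqref{pres} to eliminate the generator of one child.
What remains is a minimal resolution with one relation $m_\lambda g_\lambda$ for each bottom layer $\lambda$.
It is isomorphic to \eqref{res}, so these relations correspond to a basis $(f_\lambda)$ of $I\otimes\O_P$.

Let $H\in\gamma$.
The annihilator of $x_H$ in $G_P$ is generated by
\[
a=\frac{m_\gamma}{x_H}\Bigl(\prod_{\delta\text{ below }\gamma}m_\delta\Bigr)g_\gamma.
\]
So $N_H$ is generated by the relation $x_Ha$.
If $\gamma$ is a bottom layer, this is $f_\gamma$.
Otherwise \eqref{pres} expands it as a combination of the $f_\lambda$.
The coefficient of $f_\lambda$ is divisible by $m_\delta$ for any child $\delta$ of $\gamma$ not on the path to $\lambda$, and such a child exists.
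This proves (a) and (b).

For (c), suppose that $\sum a_\gamma g_\gamma\in(TX/TP)^*$, with $a_\gamma\in\CC$, vanishes on all tangent spaces of branches.
The branches $P_H$ show that $a_\gamma=0$ for top layers.
Assume that the coefficients of $\gamma$ and of all layers above it vanish.
Choose $H\in\delta$ and $H'\in\delta'$ in two children of $\gamma$.
The image of $G_P$ in $\O_F^2$ has basis $(1,1),(\mu,0)$, where $\mu=v_H(g_\delta)$.
Our element maps to $(a_\delta\mu,a_{\delta'}\mu)$.
By Lemma~\ref{P4} its vanishing on $TQ$ gives $a_\delta=a_{\delta'}$.
Using \eqref{pres} we may then take the coefficients of all children to be zero.
By induction the element is zero.
\end{proof}

\section{Reducible equations}\label{s4}

For an arbitrary embedding of $X$ in a smooth germ, set $K(X):=(I\cap\mm^2)/\mm I$.
This is the space of linear relations among the differentials at $0$ of a regular sequence generating $I$.
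It has dimension $c$.
A class in $K(X)$ is \emph{split} if it is represented by a product $yy'\in I$ with $y,y'\in\mm$.
Restriction to a minimal smooth subspace containing $X$ shows that neither notion depends on the embedding.

\begin{prp}\label{split}
The split classes span $K(X)$ and lie on a union of $c$ lines.
\end{prp}

For $r\ge4$ the proof uses Theorem~\ref{main} in dimension three, which in turn needs only the case $r=3$ of this section.
We first compare adjacent branches.

\begin{lem}\label{transport}
Let $Z=P\cap P'$ be an edge.
\begin{enumerate}[(a)]
\item Let $\beta$ be a component of the graph obtained from $\Gamma_P$ by deleting $Z$ and its neighbours.
Then the flats in $Z\cap\bigcup_{H\in\beta}H$ form a normal crossing divisor in $Z$ with at least $|\beta|$ components.
\item Let $\K$ be a maximal clique containing $P$ but not $P'$.
There is a maximal clique $\K'$ containing $P'$ but not $P$ with the following property.
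In every square $P,Q,Q',P'$, the edge $P\cap Q$ is a simple edge of $\K$ if and only if $P'\cap Q'$ is a simple edge of $\K'$.
In that case these two edges have the same colour.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be the kernel of $v_Z\colon G_P\otimes\O_Z\to\O_Z$.
It is the cokernel of the map from $I\otimes\O_Z$ to the covectors along $Z$ that annihilate the tangent spaces of both $P$ and $P'$.
So it is symmetric in $P$ and $P'$.

Let $\gamma$ be the layer of $Z$.
Use the relations \eqref{pres} of the layers above $\gamma$ to eliminate all generators but the top one along the path down to $\gamma$.
Since $m_\gamma=0$ on $Z$, we find
\[
G_P\otimes\O_Z\cong\O_Z\oplus E_0\oplus\bigoplus_\beta S(\beta)\otimes\O_Z,
\]
with $\beta$ as in (a).
Here $E_0$ is generated by the $g_\delta$ below $\gamma$, subject to their own relations and to $\sum_{\delta\text{ child of }\gamma}g_\delta=0$.
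It vanishes at points lying on at most one edge below $\gamma$.
By Lemma~\ref{blocks} its support has codimension at least two in $Z$.
Each $S(\beta)\otimes\O_Z$ is Cohen--Macaulay of codimension one in $Z$.
Since $E$ is the torsion submodule of $G_P\otimes\O_Z$, symmetry gives
\begin{equation}\label{sym}
\bigoplus_\beta S(\beta)\otimes\O_Z\cong\bigoplus_{\beta'}S(\beta')\otimes\O_Z,
\end{equation}
where $\beta'$ runs over the corresponding components for $P'$.

A square flat in $Z$ lies on exactly one other edge in $P$ and on exactly one other edge in $P'$.
So on either side of \eqref{sym} different summands are supported on different flats.
No $S(\beta)\otimes\O_Z$ decomposes according to a nontrivial partition of its flats.
Indeed, evaluation at $0$ factors through the map to $\O_F$ for each of its flats $F$, so it would vanish on both parts.
Thus \eqref{sym} matches each $\beta$ with a $\beta'$ having the same flats, and $S(\beta)\otimes\O_Z\cong S(\beta')\otimes\O_Z$.

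We claim that $\beta\cup\{Z\}$ or $\beta'\cup\{Z\}$ is a normal crossing divisor.
Suppose not.
By Lemma~\ref{blocks}, $\beta$ and $\beta'$ are then whole blocks and $W_\beta\ne W_{\beta'}$.
By \eqref{span}, $\Lambda:=W_\beta\cap W_{\beta'}$ has dimension $r$, and
\[
\Lambda\supseteq TZ\supseteq\bigcap_{H\in\beta}TH=TP\cap\bigcap_{H\in\beta}TP_H.
\]
So the Pl\"ucker vector of $\Lambda$ is a linear combination of those of $P$ and the $P_H$ with $H\in\beta$.
It is likewise a combination of those of $P'$ and the $P'_{H'}$ with $H'\in\beta'$.
These two sets of branches are disjoint, contradicting independence.

Say $\beta'\cup\{Z\}$ is a normal crossing divisor.
Then the flats are the $H'\cap Z$ with $H'\in\beta'$, and there is a surjection $\phi\colon\beta'\to\beta$ with $H'\cap Z\subset\phi(H')$.
This proves (a) for both $\beta$ and $\beta'$.
At a general point of $H'_1\cap H'_2\cap Z$, the module $S(\beta')$ is cyclic if and only if $H_1'\sim H_2'$.
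The module $S(\beta)$ is cyclic there if and only if $\phi(H_1')$ and $\phi(H_2')$ are equal or adjacent.
These conditions are therefore equivalent.
So $\phi^{-1}$ induces a bijection of maximal cliques, and $H'$ is simple if and only if $\phi(H')$ is.
This gives $\K'$.

Finally, consider the slice $\{x_1y_1=x_2y_2=0\}$ at a general point $p$ of a square flat.
The equations singular along two opposite edges are spanned by the same product $x_iy_i$.
If both edges are simple, their subbundles thus have the same fibre at $p$, and by continuity at $0$.
\end{proof}

In a maximal clique $\K$, being equal or joined by a non-simple edge is an equivalence relation.
Indeed, two non-simple edges of $\K$ in $P$ have comparable layers that are not bottom layers, so they lie together in a second maximal clique.
We call the classes the \emph{ports} of $\K$.
Each branch of $\K$ contains a simple edge of $\K$.
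So there are at least two ports, and the simple edges of $\K$ form a connected graph.
By Lemma~\ref{colour} they all have the same colour, the colour of $\K$.
By Lemma~\ref{transport} the same $c$ colours occur at every branch.

Fix one such colour $\kappa$, and call the simple edges of this colour \emph{$\kappa$-edges}.
The maximal cliques of colour $\kappa$ partition the branches.
Let $\K\ne\K'$ be two of them, with adjacent branches $P\in\K$ and $P'\in\K'$.
Then adjacency defines a bijection between their ports, for the following reasons.
By Lemma~\ref{transport}, every $Q\in\K$ outside the port of $P$ has a neighbour in $\K'$ outside the port of $P'$.
Applying this twice shows that every branch of $\K$ has a neighbour in $\K'$.
All its neighbours in $\K'$ lie in one port, since an edge between two of them is not simple.
Hence branches in different ports have neighbours in different ports, and the same holds with $\K$ and $\K'$ exchanged.

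Let $\Pi(P)$ be the set of ports of the clique of colour $\kappa$ through $P$.
Each edge $P\cap P'$ now gives a bijection $\Pi(P)\to\Pi(P')$, namely the identity if the two cliques agree and the above bijection otherwise.
It maps the port of $P$ to the port of $P'$ exactly when $P\cap P'$ is not a $\kappa$-edge.

\begin{lem}\label{flat}
The composite of these bijections around the triangle or square of a flat $F$ is the identity.
\end{lem}

\begin{proof}
Denote the triangle or square by $\Delta$.
If $\Delta$ contains a $\kappa$-edge then it meets at most two cliques of colour $\kappa$, by Lemma~\ref{transport}, and the claim is clear.
So assume that it does not.
For $P\in\Delta$ the composite then fixes the port of $P$, and we may assume that $|\Pi(P)|\ge3$.

\emph{The case $r=3$.}
Suppose that some branch $Q$ contains a non-simple edge.
By Lemma~\ref{blocks} its block is a path on three vertices.
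By Lemma~\ref{transport}(a) there is no further edge $Z\subset Q$, as $\dim Z=2$.
Both maximal cliques through $Q$ then have two ports, contrary to $|\Pi(Q)|=|\Pi(P)|\ge3$.
So all edges are simple, blocks are cliques, and ports are single branches.

Suppose that the cliques of another colour $\kappa'$ also have at least three members.
Lemma~\ref{transport} yields nine branches $P_{ij}$, $0\le i,j\le2$, with rows in cliques of colour $\kappa$ and columns in cliques of colour $\kappa'$, such that $P_{00},P_{i0},P_{ij},P_{0j}$ is a square for $i,j>0$.
By \eqref{span} and Lemma~\ref{blocks}, all $TP_{ij}$ lie in one space of dimension five.
In it, row $i$ spans a hyperplane $\{\xi_i=0\}$, column $j$ spans a hyperplane $\{\eta_j=0\}$, and $TP_{ij}$ is their intersection.
The six linear forms satisfy a nontrivial relation $\sum a_i\xi_i=\sum b_j\eta_j$.
Hence the nine forms $\xi_i\wedge\eta_j$ are linearly dependent, contradicting independence.

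So each colour other than $\kappa$ defines an involution on the set of branches, and $\Delta$ is a square alternating between two such colours.
By Lemma~\ref{transport} the two involutions commute and induce our bijections along the edges of $\Delta$.
The claim follows.

\emph{The case $r\ge4$.}
To each port $\tau\in\Pi(P)$ not containing $P$, attach the nonempty hypersurface $F\cap\bigcup_{Q\in\tau}Q$ of $F$.
By Lemma~\ref{transport} it is preserved by the bijections along the edges of $\Delta$.
It remains to see that different ports give different hypersurfaces.
A common component would have codimension three in $X$ and lie on four edges in $P$.
The slice along it is a mild threefold, hence semi-log canonical by Theorem~\ref{main} in dimension three.
But a smooth threefold with four boundary components through a point is not log canonical.
\end{proof}

We use two theorems of Grothendieck on a Noetherian local complete intersection ring $A$.
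By \emph{purity}, a finite \'etale cover of the complement of a closed subset of codimension at least three extends to $\Spec A$ (see \cite[X.3.3, X.3.4]{SGA2}).
By \emph{parafactoriality}, if $\dim A\ge4$ then every line bundle on the punctured spectrum is trivial (see \cite[XI.3.13]{SGA2}).

\begin{proof}[Proof of Proposition~\ref{split}]
Let $yy'\in I$ represent a nonzero split class.
We may assume that $y$ vanishes on a branch $P$.
The differential of a minimal generator of $I$ vanishes only at singular points of $X$.
So $P\cap\{y'=0\}$ contains an edge $H$, and $yy'\in N_H$.
By Lemma~\ref{colour}, the class lies on one of the $c$ colours.

Conversely, fix a colour $\kappa$.
Outside a closed subset of codimension at least three in $\Spec\O_X$, the branches through any point are a single branch, an adjacent pair, a triangle or a square.
By Lemma~\ref{flat}, the trivial covers $P\times\Pi(P)$ glue to a finite \'etale cover of this open set.
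It is trivial by purity, since $\O_X$ is strictly Henselian.
So all $\Pi(P)$ are compatibly identified with one set $\Pi$.
Fix $\tau\in\Pi$ and let $X_+$ be the union of the branches whose own port is $\tau$.
It is nonempty and differs from $X$.
Every edge between $X_+$ and a remaining branch is a $\kappa$-edge.
By Lemma~\ref{transport}, $X_+$ contains none, all, or two adjacent branches of any square.

Choose the equations of $X$ so that $f_2,\dots,f_c$ span a complement of $\kappa$ in $I/\mm I$.
Set $Y:=\{f_2=\dots=f_c=0\}$ and let $\mathfrak b\subset\O_Y$ be the ideal of $X_+$.
We show that $\mathfrak b$ is invertible in codimension three on $Y$.
This is clear where $X_+$ is locally empty or equal to $X$.
Any other point $p$ lies on a $\kappa$-edge $H$, and $f_2,\dots,f_c$ span a complement of the fibre of $N_H$ at $p$.
If $X$ is a normal crossing divisor at $p$, it follows that $Y$ is smooth at $p$.

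It remains to treat a general point $p$ of a square flat.
In the slice $\{x_1y_1=x_2y_2=0\}$ we may assume that $X_+=\{x_1=0\}$.
The class of $x_1y_1$ spans the fibre of $N_H$, so $x_1y_1,f_2,\dots,f_c$ generate the ideal of the slice.
Thus $x_1$ generates the ideal of $X_+$ in the slice of $Y$.
The equations of the slice form a regular sequence on $\O_{X_+,p}$.
By Nakayama's lemma $\mathfrak b$ is principal at $p$.

At a prime of height at least four, $\mathfrak b$ has depth at least two because $X_+$ is reduced of pure codimension one in $Y$.
Parafactoriality shows that there is no minimal prime at which $\mathfrak b$ fails to be invertible.
So $\mathfrak b=\ideal y$ and $f_1\equiv yy'$ modulo $f_2,\dots,f_c$.
Both factors lie in $\mm$ since $\emptyset\ne X_+\ne X$.
The class of $yy'$ is nonzero, and $yy'$ is singular along the edges between $X_+$ and the remaining branches.
So it spans $\kappa$.
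\end{proof}

The next two consequences restrict the linear relations among factors of equations.

\begin{lem}\label{three}
Let $X$ be defined in a smooth germ by a regular sequence $aa',bb',h_1,\dots,h_k$ with $a,a',b,b'\in\mm$.
Assume that $da$ and $db$ vanish on $TX$.
Then $a+b$ is not congruent modulo $h_1,\dots,h_k$ to a product of two elements of $\mm$.
\end{lem}

\begin{proof}
Replacing $aa'$ by $a$, or $bb'$ by $b$, or both, defines mild germs $X_a$, $X_b$, $X_{ab}$.
Let $K_0\subseteq K(X_{ab})$ be the space of relations among the $dh_i$.
By hypothesis $K(X_{ab})/K_0$ has a basis corresponding to $a$ and $b$.
The natural maps to $K(X_{ab})$ preserve split classes.
The image of $K(X)$ is $K_0$.
Modulo $K_0$, the images of $K(X_a)$ and $K(X_b)$ are the lines spanned by $a$ and $b$.
By Proposition~\ref{split} this accounts for $\dim K_0+2=\dim K(X_{ab})$ lines spanned by split classes.
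A product congruent to $a+b$ would give one more.
\end{proof}

\begin{lem}\label{prop}
Let $xx'x''$ represent a nonzero class in $K(X)$, where $x,x'\in\mm$.
If $dx'=\lambda\,dx$ on $TX$ with $\lambda\ne0$, then $dx=0$ on $TX$.
\end{lem}

\begin{proof}
If $c=1$ then $X$ is a normal crossing divisor and the claim is clear.
Otherwise Proposition~\ref{split} gives a regular sequence generating $I$ that contains $xx'x''$ and another product $yy'$ with $y,y'\in\mm$.
Replacing $yy'$ by $y$ or by $y'$ gives two mild germs with fewer branches that cover $X$.
By induction $dx$ vanishes on their tangent spaces, and so on $TX$ by Lemma~\ref{colour}(c).
\end{proof}

\section{Forest singularities}\label{s5}

Let $\Phi$ be a forest.
A \emph{source} is a vertex that no arrow enters.
An arrow is \emph{upstream} of a vertex, or of another arrow, if a directed path leads from it to the latter.
A set $U$ of arrows \emph{serves} a vertex $v$ if it contains an arrow leaving $v$.
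It is \emph{admissible} if, for each served vertex $v$, it contains exactly one arrow leaving $v$ and all arrows entering $v$.
An admissible $U$ is maximal exactly when it serves every vertex all of whose entering arrows lie in $U$.
For admissible $U$ the equations
\begin{equation}\label{YU}
x_e=0\quad(e\in U),\qquad q_v=0\quad(v\text{ not served by }U)
\end{equation}
define a subspace $Y_U\subseteq X_\Phi$.
There is one equation for each vertex.

\begin{prp}\label{models}
The germ $X_\Phi$ is an independent, semi-log canonical complete intersection.
Its branches are the $Y_U$ with $U$ maximal.
\end{prp}

\begin{proof}
We argue with the affine schemes defined by the same equations.
Order the vertices compatibly with the arrows.
Given a point of $X_\Phi$, run through the vertices in order.
Whenever all entering arrows have been chosen, choose a leaving arrow whose coordinate vanishes.
This shows that the $Y_U$ with $U$ maximal cover $X_\Phi$.

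Let $U$ be maximal.
In reverse order, each $q_v$ in \eqref{YU} can be solved for an entering arrow outside $U$.
So $Y_U$ is an affine space, and it contains points with $x_e\ne0$ for all $e\notin U$.
At such a point the $q_v$ of the served vertices generate $\ideal{x_e\mid e\in U}$.
Hence $X_\Phi$ is a reduced complete intersection with the stated branches.

The conormal space of $Y_U$ at $0$ has Pl\"ucker vector $\sum_b\pm\bigwedge_vdx_{b(v)}$.
Here $b$ assigns to a served vertex its leaving arrow in $U$, and to any other vertex an entering arrow outside $U$.
As $\Phi$ has no cycles, an injective assignment of incident arrows to all vertices is determined by its image.
It also determines $U$.
So different $U$ involve disjoint sets of basis vectors, and $X_\Phi$ is independent.

Multiplying the sums in \eqref{qv} by a parameter $t$ gives a flat family of complete intersections.
The fibres with $t\ne0$ are isomorphic to $X_\Phi$ by rescaling coordinates.
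The fibre at $t=0$ is polystable, hence semi-log canonical.
This property is open in flat Gorenstein families over a smooth curve, by inversion of adjunction (see \cite[\S4.1]{Kol13}).
\end{proof}

Choose one leg, the \emph{root}, in each component of $\Phi$.
The roots and all arrows pointing towards them form a maximal admissible set $U$, which we call \emph{rooted}.
At most one arrow entering a given vertex lies outside $U$.
Therefore
\begin{equation}\label{rooted}
TY_U=\{x_e=0\text{ for all roots $e$ and all arrows $e$ that are not legs}\}.
\end{equation}

Now let $X$ be mild and singular with $r\ge3$.
A \emph{presentation} of $X$ consists of a forest $\Phi$ with $c$ sources, a smooth germ $M$, and functions $x_e\in\mm_M$ such that the $q_v$ form a regular sequence defining $X$ in $M$.
The $q_v$ of the sources lie in $\mm_M^2$, so the remaining $q_v$ have linearly independent differentials at $0$.
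By Proposition~\ref{split} there is a presentation consisting of $c$ isolated vertices with two legs each.

Given a presentation, \eqref{YU} defines mild complete intersections $X_U\subseteq X$.
At a smooth point of $X$ the $dq_v$ are independent, so its image is a smooth point of $X_\Phi$.
Hence the $X_U$ for different maximal $U$ have no common branch, and $X_\Phi$ has at most as many branches as $X$.
We fix a presentation for which $X_\Phi$ has the largest possible number of branches.

\begin{lem}\label{smooth}
For every rooted set $U$, the germ $X_U$ is smooth.
\end{lem}

\begin{proof}
Let $R$ be the space of formal linear combinations of the $x_e$ whose differential vanishes on $TX$.
It contains the span $R_0$ of the sums $\sigma_v:=\sum_{e\text{ enters }v}x_e$, and $d\sigma_v=dq_v$ at $0$.
An element of $K(X_V)$, for $V$ admissible, is a linear combination of the equations \eqref{YU}.
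Its \emph{$x$-part} lies in $R$ and is supported on $V$.
Conversely, every element of $R$ supported on $V$ is congruent modulo $R_0$ to such an $x$-part.
If $V$ serves every non-source whose entering arrows all lie in $V$, then no nonzero $x$-part lies in $R_0$, by the independence of the $dq_v$.

Suppose that $X_U$ is singular.
Then $U$ supports an element of $R\setminus R_0$.
Choose a minimal admissible $V\subseteq U$ supporting some $\ell\in R\setminus R_0$.
Call $e\in V$ \emph{terminal} if it does not enter a vertex served by $V$.
Removing a terminal arrow preserves admissibility.
So every element of $R\setminus R_0$ supported on $V$ involves every terminal arrow.
In particular, $V$ serves each non-source $v$ whose entering arrows all lie in $V$, since otherwise we could subtract a multiple of $\sigma_v$ from $\ell$.

\emph{Case 1: all terminal arrows are legs.}
These legs $\rho_1,\dots,\rho_k$ are roots of $U$, so they lie in different components.
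Every other arrow of $V$ is upstream of exactly one of them.
Proposition~\ref{split} for $X_V$ gives $y,y'\in\mm_M$ with
\[
yy'=\sum_{e\in V}a_ex_e+\sum_{v\text{ not served}}b_vq_v
\]
and nonzero $x$-part.
By the above, the $a_{\rho_i}$ are units.

For any arrow $e$ leaving a vertex $v$, we may replace $x_e$ by $ux_e+h$, where $u$ is a unit and $h$ lies in the ideal of the arrows upstream of $e$.
We claim that this can be compensated by changes upstream of $e$, so that the equations of $v$ and of all vertices upstream of it only change by units.
Indeed, write $h=\sum_zh_z$ over the arrows $z$ entering $v$, with $h_z$ in the ideal of $z$ and its upstream arrows.
Let $m\in\mm_M$ be the product of the $x_{e'}$ for the other arrows $e'$ leaving $v$.
Replacing each $x_z$ by $ux_z+mh_z$ multiplies $q_v$ by $u$.
This replacement is again of the same form, so the claim follows by induction.

Applying this to the $\rho_i$, we may assume that $yy'\equiv\sum_ix_{\rho_i}$ modulo the $q_v$.
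Add to $\Phi$ a vertex entered by $\rho_1,\dots,\rho_k$, with two new legs carrying $y$ and $y'$.
Replace $M$ by $M\times(\CC,0)$ with new coordinate $t$, and replace $x_{\rho_1}$ by $x_{\rho_1}+t$.
By Nakayama's lemma the new equations generate the ideal of $X\times\{0\}$.
This is a presentation by a forest with more branches, a contradiction.

\emph{Case 2: a terminal arrow $e$ enters a vertex $v$.}
Let $V^+$ be the union of $V$ and all arrows upstream of $v$.
It does not serve $v$.

Suppose first that $V^+$ is admissible.
Choose an arrow $z\notin V$ entering $v$, and set $V':=V^+\setminus\{e,z\}$.
This set is admissible.
Modulo the coordinates in $V'$, the equations of $X_{V'}$ include
\begin{equation}\label{bad}
x_za',\qquad x_eb',\qquad x_z+x_e-\prod_{d\text{ leaves }v}x_d,\qquad\text{where }a',b'\in\mm_M.
\end{equation}
On $TX_{V'}$ the relation $\ell$ gives $dx_e=0$, and the third equation then gives $dx_z=0$.
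This contradicts Lemma~\ref{three}.

Suppose now that $V^+$ is not admissible.
The arrows upstream of $v$ that are not in $U$ form a directed path $A$ from a vertex $u$ to $v$.
It is an initial segment, traversed backwards, of the path from $v$ to the root.
Among the vertices of $A$, only $u$ can be served by $U$.
So $V$ serves $u$, and it contains a directed path $A'$ from $u$ towards the root, ending with a terminal arrow $e'\ne e$.
Let $z$ be the last arrow of $A$.
The set $V':=V^+\setminus(A\cup A'\cup\{e\})$ is admissible.

Work modulo the coordinates in $V'$.
The equation of an interior vertex of $A$ or $A'$ expresses the coordinate of the entering arrow of the path as the product over the leaving arrows.
Substituting, the equation of $u$ becomes a multiple of $x_zx_{e'}$.
So $X_{V'}$ again has equations \eqref{bad}, now with $x_{e'}$ dividing $a'$.
On $TX_{V'}$ we have $dx_d=0$ for $d\in A'\setminus\{e'\}$.
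The relation $\ell$ therefore makes $dx_{e'}$ a multiple of $dx_e=-dx_z$ with nonzero factor.
By Lemma~\ref{prop}, $dx_z=dx_e=0$ on $TX_{V'}$.
This again contradicts Lemma~\ref{three}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Propositions~\ref{models} and \ref{crit} show that (d) implies (c), and (c) implies (b).
Assume (b).
Then $X$ is a normal crossing divisor in codimension one, so it satisfies SNCC by Proposition~\ref{crit}.
The surfaces $M_3$ and $M_4$ are not semi-log canonical, because each of their planes contains three double lines through $0$.
This gives (a).

Assume (a), so that $X$ is mild.
For $r\le2$, (d) follows from Lemma~\ref{basic} and Theorem~\ref{surf}.
For smooth $X$ take the empty forest.
Otherwise use the presentation fixed above and the spaces $R_0\subseteq R$ from the proof of Lemma~\ref{smooth}.
The equations of the non-sources define smooth germs $M_0\supseteq X$ and $M_\Phi\supseteq X_\Phi$, with $TM_0=TX$.
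The $x_e$ define a map $\psi\colon M_0\to M_\Phi$ with $X=\psi^{-1}(X_\Phi)$.
It suffices to show that $\psi$ is a submersion.

Write $(TM_\Phi)^*=E\oplus L_1\oplus\dots\oplus L_s$.
Here $E$ is spanned by the arrows that are not legs, and $L_i$ has as a basis the legs of the $i$th component of $\Phi$.
Let $\epsilon$ generate the top exterior power of $E$.
By \eqref{rooted}, the branch of $X_\Phi$ with roots $\rho_1,\dots,\rho_s$ has conormal Pl\"ucker vector
\[
\epsilon\wedge dx_{\rho_1}\wedge\dots\wedge dx_{\rho_s}.
\]
By Lemma~\ref{smooth} these vectors pull back to the conormal Pl\"ucker vectors of distinct branches of $X$.
By independence, $\psi^*$ is injective on their span.

Suppose that $\psi^*$ kills a nonzero covector $\ell=\ell_0+\ell_1+\dots+\ell_s$, with $\ell_0\in E$ and $\ell_i\in L_i$.
Let $\lambda_i:=\ell_i$ if $\ell_i\ne0$, and let $\lambda_i\in L_i$ be any nonzero element otherwise.
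Then $\epsilon\wedge\lambda_1\wedge\dots\wedge\lambda_s$ is a nonzero element of the above span.
It is divisible by $\ell$, so $\psi^*$ kills it.
This contradiction proves (d).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A forest has at least twice as many arrows as vertices, and $\dim X_\Phi$ is the difference of these numbers.
So there are only finitely many forests with $\dim X_\Phi\le r$.

For the second claim, polystable germs satisfy (d) of Theorem~\ref{main}.
Conversely, let $X\cong X_\Phi\times(\CC^k,0)$ have a complete intersection as its tangent cone.
If exactly one arrow enters some vertex, eliminating its coordinate contracts this arrow without changing $X_\Phi$.
So either $X$ is polystable, or we may assume that two arrows $z,z'$ enter a vertex $v$.

In the latter case, let $\Phi_z$ and $\Phi_{z'}$ be the parts of $\Phi$ cut off from $v$ by deleting $z$ and $z'$.
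They contain legs $\rho$ and $\rho'$.
Fix roots in the other components, and let $U$ and $U'$ be the rooted sets for $\rho$ and $\rho'$.
Let $U''$ omit $z$ and $z'$, agree with $U'$ on $\Phi_{z'}$, and agree with $U$ elsewhere.
It is maximal admissible, and $TY_{U''}\supset TY_U\cap TY_{U'}$ by \eqref{rooted}.
So three branches of the tangent cone meet in codimension one.
But the tangent cone is an independent complete intersection by Lemma~\ref{basic}(a), and this contradicts Lemma~\ref{basic}(d).
\end{proof}

\end{document}
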